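\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}
\setcounter{tocdepth}{1}

\title[Curvature of the K\"ahler-Ricci flow on singular varieties]{Scalar curvature bounds for the K\"ahler-Ricci flow on singular varieties}
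\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler space with log terminal singularities. We show that the weak K\"ahler-Ricci flow on $X$ has bounded scalar curvature at every positive time, and that Perelman's uniform estimates hold on every log terminal Fano variety. The method also shows that singular K\"ahler-Einstein metrics define RCD spaces.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(X,\om)$ be a connected compact normal K\"ahler space of dimension $n\ge 2$ with log terminal singularities, and let $U$ be its regular locus. Our aim is to control, up to the singular set, the scalar curvature $S$ of the K\"ahler-Ricci flow
$$
\frac{\partial \om_t}{\partial t}=-\Ric(\om_t),\qquad \om_t\in\{\om\}-t\,c_1(X).
$$
The flow is defined until the time $T_{max}$ at which this class stops being K\"ahler. By a \emph{weak flow} we mean a solution which, for $t>0$, is smooth on $U$ and has bounded potentials (Definition \ref{def:flow}). Song and Tian \cite{ST17} introduced weak flows in connection with the Minimal Model Program, see also \cite{BG13}. Guedj and Zeriahi \cite{GZ13} constructed them from initial currents with zero Lelong numbers. Our first result is the following.

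\begin{thmA}
Let $(\om_t)$ be a weak flow on $X$ and let $I\subset\,]0,T_{max}[$ be a compact interval. There exists $C>0$ such that
$$
|S(\om_t)|\le C \quad\text{and}\quad \om_t\ge C^{-1}\om \quad\text{on } U\times I .
$$
\end{thmA}

The scalar curvature was bounded in \cite{ST17} when $X$ is projective and admits a crepant resolution. On a general resolution the flow is twisted by the exceptional divisors, and those with positive discrepancy contribute with a negative sign. The usual gradient estimate requires a non-negative twist, as in \cite{CS16,LZ17}, so it breaks down already for terminal singularities.

We start from the key estimate of \cite{GZ13}, which does not see this sign. If $\f_t$ denotes the potential of $\om_t$, the function
$$
H=t\dot\f_t-(\f_t-\f_0)-nt
$$
is a subsolution of the heat equation. Together with the theorems of Skoda and Ko\l odziej, this bounds $\f_t$ and $\dot\f_t$ for $t>0$. Now $\partial_tH=-(tS+n)$, so these bounds control the time integral of $S$ at each point. We turn them into an $L^2$ bound on the Ricci curvature, and then into a pointwise bound on $S$. The main new tool is a Hessian estimate across the singular set (Theorem \ref{thm:hess}).

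\medskip

When $X$ is Fano we obtain bounds which are uniform in time. Distances are measured by lengths of paths in $U$.

\begin{thmB}
Let $X$ be a Fano variety with log terminal singularities. Let $(\tilde\om_s)_{s>0}$ be a weak solution in $c_1(X)$ of the normalized flow $\partial_s\tilde\om_s=-\Ric(\tilde\om_s)+\tilde\om_s$, with normalized Ricci potential $h_s$.
\begin{itemize}
\item[(i)] There exists $C>0$ such that for all $s\ge1$, $x\in U$ and $0<r\le1$,
$$
\sup_U\big(|h_s|+|\nabla h_s|+|S(\tilde\om_s)|\big)+\mathrm{diam}(U,\tilde\om_s)\le C,
\qquad \vol B(x,r)\ge C^{-1}r^{2n}.
$$
\item[(ii)] If $X$ admits a K\"ahler-Einstein metric $\om_{KE}$, there are $g_s\in\Aut_0(X)$ such that $g_s^*\tilde\om_s\to\om_{KE}$ in $\mathcal C^\infty_{loc}(U)$ as $s\to+\infty$.
\end{itemize}
\end{thmB}

For smooth $X$ these results are due to Perelman, see \cite{SeT08}. The lack of such estimates on singular varieties is pointed out in \cite{BBEGZ19}, where a variational argument gives convergence in the sense of currents when the Mabuchi functional is proper. To our knowledge the problem has remained open for general log terminal singularities. Along the way we prove that Perelman's entropy is monotone on every log terminal projective variety (Theorem \ref{thm:entropy}).

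\medskip

In section \ref{sec:rcd} we apply the Hessian estimate to a self-similar flow. This yields:

\begin{thmC}
Let $\om_{KE}\in\{\om\}$ be a singular K\"ahler-Einstein metric on $X$ with bounded potentials and Einstein constant $\lambda$. The metric completion of $(U,\om_{KE})$, endowed with the Riemannian volume of $U$, is a compact non-collapsed $\mathrm{RCD}(\lambda,2n)$ space.
\end{thmC}

This property is conjectured and studied in \cite{Sze24,GS25,FGS25}. Sz\'ekelyhidi \cite{Sze24} proved it when $\om_{KE}$ can be approximated by constant scalar curvature metrics, Guo-Song \cite{GS25} under a positivity assumption on a resolution, and Fu-Guo-Song \cite{FGS25} for projective threefolds.

We do not discuss whether this completion is homeomorphic to $X$. Nor do we study the flow as $t\to0$, for which we refer to the conjectures of Guo-Song-Sturm \cite{GSS26}.

\section{Strategy of the proof}

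\subsection{The scalar equation}

We normalize $d^c$ so that $dd^c=i\partial\bar\partial$, and $c_1(X)$ so that it contains the Ricci forms. Fix a smooth metric on $K_X$, with curvature $\chi$ and adapted measure $\mu$. Thus $\chi=dd^c\log\mu$ on $U$. Set $\theta_t=\om+t\chi$.

\begin{defi}\label{def:flow}
A \emph{weak flow} is a family $\om_t=\theta_t+dd^c\f_t$, $0<t<T_{max}$, of K\"ahler forms on $U$ such that
\begin{equation}\label{eq:flow}
\om_t^n=e^{\dot\f_t}\mu ,
\end{equation}
where $\f$ is smooth on $U\times\,]0,T_{max}[$ and bounded on $U\times I$ for every compact interval $I\subset\,]0,T_{max}[$.
\end{defi}

Replacing $\mu$ by $e^\xi\mu$ replaces $\f_t$ by $\f_t-t\xi$. Given $T<T_{max}$, we may and will choose $\mu$ so that $\theta_T$ is K\"ahler. Then $c\,\om\le\theta_t\le c^{-1}\om$ on $[0,T]$, for some $c>0$.

Let $\pi:Y\to X$ be a log resolution obtained by blowing up over the singular set. We identify $U$ with the complement of the exceptional divisor $\bigcup E_i$, where $E_i=(s_i=0)$, and we omit $\pi^*$. For suitable $b_i>0$ and suitable hermitian metrics,
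$$
\psi:=\sum b_i\log|s_i|^2\le-1,\qquad \om_Y:=(\om+dd^c\psi)|_U \text{ extends to a K\"ahler form on } Y .
$$
Moreover $\mu=e^{\psi^+-\psi^-}\om_Y^n$. Here $\psi^\pm=\sum a_i^\pm\log|s_i|^2$ up to smooth functions, with $a_i^\pm\ge0$ and $a_i^-<1$. In particular $\mu/\om_Y^n\in L^p$ for some $p>1$.

We shall use the following extension of the theorems of Yau and Ko\l odziej.

\begin{thm}[\cite{EGZ08,EGZ09,Pau08}]\label{thm:egz}
Let $\theta$ be a K\"ahler form on $X$, let $0\le\e\le1$ and $p>1$. If $v$ is a bounded $(\theta+\e\om_Y)$-psh function on $Y$ with $(\theta+\e\om_Y+dd^cv)^n=m\,\om_Y^n$, then the oscillation of $v$ is bounded in terms of $\theta$, $p$ and $\|m\|_{L^p}$, independently of $\e$.

If $m>0$ is smooth on $Y$ and $\int m\,\mu=\int\theta^n$, then $(\theta+dd^cv)^n=m\,\mu$ has a bounded $\theta$-psh solution, and this solution is smooth on $U$.
\end{thm}

The flows of \cite[Theorem 7.5]{GZ13} are weak flows. Indeed they are limits of bounded flows for which $H\le0$, hence $\om_t^n\le C_te^{-\f_0/t}\mu$. When $\f_0$ has zero Lelong numbers on $Y$, Skoda's theorem shows that Theorem \ref{thm:egz} applies for every $t>0$.

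\subsection{Outline}

The function $H$ differs only by $\f_0-nt$ from $-u$, where
$$
u:=\f_t-t\dot\f_t .
$$
Set $\tau=\tr_{\om_t}\om$ and $\Box=\partial_t-\Delta$, with $\Delta=\tr_{\om_t}dd^c$. Differentiating \eqref{eq:flow} gives
\begin{equation}\label{eq:evol}
\partial_t\om_t^n=-S\om_t^n,\qquad \ddot\f=-S,\qquad \Box\dot\f=\tr_{\om_t}\chi,\qquad \Box S=|\Ric|^2,
\end{equation}
\begin{equation}\label{eq:u}
\Box u=\tau-n,\qquad t\,\Ric(\om_t)=\om-\om_t+dd^cu,\qquad \dot u=tS .
\end{equation}
We are going to prove successively that, locally uniformly in time,
\begin{enumerate}
\item $u$ is bounded and $S\ge-n/t$;
\item the maximum principle holds on $U$ for functions with no flux through the singular set, and $\tau$ is bounded;
\item $dd^cu$ is square integrable, and then so is the full Hessian of $u$;
\item $\nabla u$ and $S$ are bounded.
\end{enumerate}
Only the first step uses smooth flows on $Y$. The other steps take place on $U$, where there is no twist.

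\subsection{Notations}

Throughout, $I=[t_1,t_2]$ is an arbitrary compact interval in $]0,T_{max}[$. Unless stated otherwise, $C$ denotes constants which may depend on the flow and on $I$. We write $\int w=\int_Uw\,\om_t^n$ and $\iint w=\int_I\int w\,dt$. The spaces $L^p$ refer to $\iint$, and the spaces $L^p(U)$ refer to a fixed time.

In a unitary frame for $\om_t$ we set $\langle\nabla v,\nabla w\rangle=\mathrm{Re}\sum v_jw_{\bar j}$ and
$$
|\nabla\nabla v|^2=\sum|v_{jk}|^2,\qquad |dd^cv|^2=\sum|v_{j\bar k}|^2,\qquad |\nabla^2v|^2=|\nabla\nabla v|^2+|dd^cv|^2 .
$$
For a $(1,0)$-form $Z$ we put $\dv Z=\mathrm{Re}\sum\nabla_{\bar k}Z_k$. If $v$ is smooth and $Q=|\nabla v|^2$, then
\begin{equation}\label{eq:bochner}
\begin{gathered}
\Delta Q=|\nabla^2v|^2+\Ric(\nabla v,\nabla v)+2\langle\nabla\Delta v,\nabla v\rangle,\\
\partial_tQ=\Ric(\nabla v,\nabla v)+2\langle\nabla\dot v,\nabla v\rangle,\qquad
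|\nabla Q|^2\le2Q|\nabla^2v|^2 .
\end{gathered}
\end{equation}
We truncate non-negative functions with the bounded concave functions $\beta_L(x)=Lx/(L+x)$. They satisfy $x\beta_L'\le\beta_L\le x$ and $x|\beta_L''|\le2$. As $L\to+\infty$, we have $\beta_L'\nearrow1$ and $\beta_L''\to0$.

\section{Bounds on $\dot\f_t$ and on the metric}

The arguments of this section are those of \cite{GZ13,ST17,BG13}; see also \cite{GLZ20} for the concavity in time. We give them because we need the rate of degeneration of $\om_t$ near the singular set.

\begin{prop}\label{prop:basic}
On $U\times I$ we have $S\ge-n/t$, $|\dot\f_t|\le C$ and $\om_t\ge e^{C\psi}\om_Y$.
\end{prop}

\begin{proof}
Fix $0<t_0<t'<t_1$ and $t_2<T<T_{max}$. Define $\psi^\pm_\e$ by replacing $|s_i|^2$ with $|s_i|^2+\e$, and set $\mu_\e=e^{\psi_\e^+-\psi_\e^-}\om_Y^n$. Then $C\psi\le\psi^\pm_\e\le C$ and $dd^c\psi_\e^\pm\ge-C\om_Y$.

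By \cite{Dem92} and Dini's theorem there are smooth strictly $(\theta_{t_0}+\e\om_Y)$-psh functions on $Y$ which are uniformly bounded and converge to $\f_{t_0}$ locally uniformly on $U$. We take them as initial data at time $t_0$ for the smooth flows
$$
(\om^\e_t)^n=e^{\dot\f^\e_t}\mu_\e,\qquad \om_t^\e=\theta_t+\e\om_Y+dd^c\f_t^\e ,
$$
which exist on $Y\times[t_0,T]$ by \cite{TZ06}. In this proof $\Box$ refers to $\om_t^\e$, and constants are independent of $\e$.

\smallskip
\emph{Step 1: the potential and its time derivatives.} For $a\in\{c,c^{-1}\}$, let $v_{a,\e}$ solve $(a\om+\e\om_Y+dd^cv)^n=c_{a,\e}\mu_\e$ with $\sup v=0$. Both $v_{a,\e}$ and $\log c_{a,\e}$ are uniformly bounded, by Theorem \ref{thm:egz}. The maximum principle yields
$$
v_{c,\e}-C(1+t)\le\f^\e_t\le v_{1/c,\e}+C(1+t).
$$
As in \cite[Proposition 3.1]{GZ13}, the function $H=(t-t_0)\dot\f_t^\e-(\f_t^\e-\f_{t_0}^\e)-n(t-t_0)$ satisfies $\Box H=-\tr_{\om_t^\e}\om^\e_{t_0}\le0$. Thus $H\le0$, and $\dot\f^\e\le C$ for $t\ge t'$.

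Next, $\Box\ddot\f^\e=-|\partial_t\om_t^\e|^2\le-(\ddot\f^\e)^2/n$, so that $\ddot\f^\e\le n/(t-t_0)$. For $t'\le t\le t_2$ this gives $\f^\e_T\le\f^\e_t+(T-t)\dot\f^\e_t+C$, hence $\dot\f_t^\e\ge-C$.

\smallskip
\emph{Step 2: the metric.} For $C$ large, the form $\alpha=C\om_Y+dd^c\psi_\e^-$ is positive and dominates $\partial_t\om_t^\e+\Ric(\om_t^\e)$. Set $\ell=\log\tr_{\om_Y}\om_t^\e+\psi_\e^-$. The Aubin-Yau inequality, together with $\tr_{\om_Y}\alpha\le(\tr_{\om_Y}\om_t^\e)(\tr_{\om_t^\e}\alpha)$, gives
$$
\Box\ell\le C\tr_{\om_t^\e}\om_Y .
$$
On $U\times[t',t_2]$ we also have, by Step 1,
$$
\ell\le C+(n-1)\log\tr_{\om_t^\e}\om_Y,\qquad \Box(\f^\e-c\psi)\ge c\tr_{\om_t^\e}\om_Y-C .
$$
For $A$ large, $w=(t-t')\ell-A(\f^\e-c\psi)$ therefore satisfies $\Box w\le C-\tr_{\om_t^\e}\om_Y$. This function tends to $-\infty$ near the exceptional divisor. At its maximum either $t=t'$ or $\tr_{\om_t^\e}\om_Y\le C$, and in both cases $w\le C$. Hence $\om_t^\e\le e^{-C\psi}\om_Y$ on $U\times I$. Since $(\om_t^\e)^n\ge e^{C\psi}\om_Y^n$, we obtain $\om_t^\e\ge e^{C\psi}\om_Y$.

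\smallskip
\emph{Step 3: convergence.} Let $v\le0$ be a bounded solution of $(c\om+dd^cv)^n=c'\mu$ and set $b=(v+c\psi)/2$. Then
$$
\theta_t+dd^cb\ge\tfrac12(c\om+dd^cv)+\tfrac c2\om_Y .
$$
We claim that there is $C_0$ such that, for every $0<\delta<1$ and all sufficiently small $\e$,
$$
(1-\delta)\f+\delta b-C_0\delta(1+t)\le\f^\e,\qquad (1-\delta)\f^\e+\delta b-C_0\delta(1+t)\le\f
$$
on $U\times[t_0,T]$. Both inequalities are clear outside a compact set $K_\delta\subset U$, because $b\to-\infty$. For small $\e$ we have $\e\le c\delta/2$, and on $K_\delta$ we have $|\f^\e_{t_0}-\f_{t_0}|\le\delta$ and $|\log(\mu_\e/\mu)|\le\delta$. By concavity of $\log\det$, each left hand side is then a strict subsolution on $K_\delta$ of the equation solved by the right hand side. The maximum principle proves the claim.

Thus $\f^\e\to\f$ locally uniformly, and the inequalities of Steps 1 and 2 pass to the limit in the sense of distributions. Letting $t_0\to0$ gives $S=-\ddot\f\ge-n/t$.
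\end{proof}

\section{A maximum principle on the regular locus}

\subsection{Cut-off functions}

The factor $k$ in the next lemma reflects the fact that the singular set has complex codimension at least two. A similar removal of logarithmic singularities is used for K\"ahler-Einstein metrics in \cite{CCHSTT25}.

\begin{lem}\label{lem:cutoff}
There are functions $\eta_k\in\mathcal C_c^\infty(U)$, with $0\le\eta_k\nearrow1$, such that $|\Delta\eta_k|\le e^{Ck}$ on $U\times I$ and
$$
k\int\big(|\Delta\eta_k|+|\nabla\eta_k|^2\big)\longrightarrow0
$$
pointwise and boundedly on $I$.
\end{lem}

\begin{proof}
The current $\om_t$ has bounded potentials on $Y$. By the Chern-Levine-Nirenberg inequality, $\int_Y|\psi|\,\om_Y\wedge\om_t^{n-1}\le C$. Therefore
$$
m_t(k):=\int_{\{\psi\le1-k\}}\om_Y\wedge\om_t^{n-1}
$$
satisfies $k\,m_t(k)\to0$ pointwise and boundedly.

Bedford-Taylor products do not charge divisors, and $\dim\pi(E_i)\le n-2$. Hence
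\begin{equation}\label{eq:codim}
\int_U(\om_Y-\om)\wedge\om_t^{n-1}=\int_Y(\om_Y-\om)\wedge\theta_t^{n-1}=-2\pi\sum b_i\int_{E_i}\theta_t^{n-1}=0 .
\end{equation}
Let $\gamma$ be smooth and convex, with $\gamma'=0$ on $]-\infty,-2]$, $\gamma'=1$ on $[1,+\infty[$ and $\gamma''>0$ on $[-1,0]$. Stokes' theorem on $U$ gives $\int_Udd^c\gamma(\psi+k)\wedge\om_t^{n-1}=0$. With \eqref{eq:codim}, this reads
$$
\int_U\gamma''(\psi+k)\,d\psi\wedge d^c\psi\wedge\om_t^{n-1}
=\int_U\big(1-\gamma'(\psi+k)\big)(\om_Y-\om)\wedge\om_t^{n-1}\le m_t(k).
$$
Take $\eta_k=\eta(\psi+k)$, where $\eta$ is smooth and non-decreasing, equal to $0$ on $]-\infty,-1]$ and to $1$ on $[0,+\infty[$. As $\pm dd^c\psi\le C\om_Y$ on $U$, we get $\int(|\Delta\eta_k|+|\nabla\eta_k|^2)\le Cm_t(k)$. The pointwise bound follows from $|d\psi|_{\om_Y}\le e^{-C\psi}$ and Proposition \ref{prop:basic}.
\end{proof}

\subsection{Functions with no flux}

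\begin{defi}
A continuous function $w$ on $U\times I$ \emph{has no flux} if
$$
\int_{J}\zeta(t)\int w\,\Delta\eta_k\;dt\longrightarrow0
$$
for every compact interval $J\subset I$ and every $\zeta\in\mathcal C^\infty(I)$.
\end{defi}

These functions form a module over $\mathcal C^\infty(I)$.

\begin{lem}\label{lem:flux}
The function $w$ has no flux in each of the following cases:
\begin{itemize}
\item[(i)] $e^{a|w|}\in L^1$ for some $a>0$, for instance when $w$ is bounded;
\item[(ii)] $w$ is smooth and $\nabla w\in L^2$.
\end{itemize}
\end{lem}

\begin{proof}
For every $N$, the integral of $|w\Delta\eta_k|$ over $\{|w|\le Nk\}$ tends to zero by Lemma \ref{lem:cutoff}. On the complement $|w\Delta\eta_k|\le Ce^{Ck-aNk/2}e^{a|w|}$. Choosing $N$ large proves (i). For (ii), integrate by parts and use $\|\nabla\eta_k\|_{L^2}\to0$.
\end{proof}

\begin{prop}\label{prop:max}
Let $w$ be smooth on $U\times I$.
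\begin{itemize}
\item[(i)] If $w_+$ has no flux and $\Box w\le A$, then $w\le\sup_Uw(\cdot,t_1)+A(t-t_1)$.
\item[(ii)] If $w$ is bounded, $w(\cdot,t_1)\le0$ and $\Box w\le A|\nabla w|$ on $\{w>0\}$, then $w\le0$.
\item[(iii)] If $w$ is bounded and $\Box w\le A-G$ with $G\ge0$, then $G\in L^1$.
\end{itemize}
\end{prop}

Note that $w_+$ has no flux when $w$ is bounded from below and has no flux.

\begin{proof}
For every function $z$ of class $\mathcal C^2$,
\begin{equation}\label{eq:mass}
\frac{d}{dt}\int\eta_kz=\int\eta_k(\Box z-Sz)+\int z\,\Delta\eta_k .
\end{equation}
Assume that $z\ge0$ has no flux, vanishes at time $t_1$ and satisfies $\Box z\le Cz$. Recall that $S$ is bounded from below. Multiplying \eqref{eq:mass} by $e^{-C't}$ with $C'$ large, integrating in time and letting $k\to+\infty$, we find $z\equiv0$.

In (i), subtracting an affine function of $t$, we may assume that $A=0$ and $w(\cdot,t_1)\le0$. Take $z=\gamma(w)$, where $\gamma$ is smooth and convex, vanishes exactly on $]-\infty,0]$, and equals $x-1$ for $x\ge2$. Then $z-w_+$ is bounded, so $z$ has no flux. In (ii) take $z=w_+^3$, which satisfies $\Box z\le A^2z$. For (iii), apply \eqref{eq:mass} to $z=w-\inf w$.
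\end{proof}

\subsection{Bounding $\om_t$ from below}

\begin{prop}\label{prop:schwarz}
On $U\times I$ we have $\tau\le C$ and
\begin{equation}\label{eq:tau}
\Box\tau\le C-C^{-1}|\nabla\tau|^2 .
\end{equation}
Moreover $\nabla\tau$, $\nabla u$ and $\nabla\dot\f$ belong to $L^2$.
\end{prop}

\begin{proof}
Locally on $X$, the form $\om$ is induced by a smooth K\"ahler metric on an open subset of $\C^N$. Its bisectional curvature on $U$ is therefore bounded from above, and the parabolic Chern-Lu inequality gives $\Box\log\tau\le B\tau$. Also $\Box\f\ge c\tau-C$.

For $A$ large, $w=(t-t_1)\log\tau-A\f$ thus satisfies $\Box w\le C$. The integral $\int\tau=n\int_U\om\wedge\om_t^{n-1}$ is bounded, so $w_+$ has no flux by Lemma \ref{lem:flux}(i). Proposition \ref{prop:max}(i) yields $(t-t_1)\log\tau\le C$. Since $I$ is arbitrary, $\tau\le C$.

Inequality \eqref{eq:tau} follows from $\Box\tau=\tau\,\Box\log\tau-|\nabla\tau|^2/\tau$. Finally $\Box u$ and $\Box\dot\f$ are now bounded, and we apply Proposition \ref{prop:max}(iii) to $\tau$, $u^2$ and $\dot\f^2$.
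\end{proof}

\section{Integral bounds}

\subsection{Bounding the Ricci curvature}

The mean value $\int\f_t\,d\mu$ is differentiated twice in \cite[Lemma 2.5]{GZ13}. Differentiating it once more leads to the following bound.

\begin{prop}\label{prop:ric}
The tensor $\Ric(\om_t)$ belongs to $L^2$. Hence so do $dd^cu$ and $\dot u$.
\end{prop}

\begin{proof}
Choose a constant $A$ so that $R=S+A\ge0$ on a neighborhood of $I$. Since $S=-\ddot\f$, the time integral of $R$ is bounded on $U$. Thus $\int_UR\,d\mu$ is integrable in time. Increasing $t_2$ slightly, we may assume that it is finite at $t_2$.

We have $\Delta\dot\f=-S-\tr_{\om_t}\chi\le C$, hence $\Delta e^{-\dot\f}\ge-C$. We also have $\Box\beta_L(R)\ge\beta_L'(R)|\Ric|^2$. As $\mu=e^{-\dot\f}\om_t^n$ does not depend on $t$,
\begin{align*}
\frac d{dt}\int_U\eta_k\beta_L(R)\,d\mu&=\int_U\eta_k\,\Box\beta_L(R)\,d\mu+\int\beta_L(R)\,\Delta(\eta_ke^{-\dot\f})\\
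&\ge\int_U\eta_k\beta_L'(R)|\Ric|^2d\mu-C\int_UR\,d\mu-CL\int\big(|\Delta\eta_k|+|\nabla\eta_k||\nabla\dot\f|\big).
\end{align*}
Integrate over $I$, let $k\to+\infty$ and then $L\to+\infty$. This shows that $\Ric\in L^2$. The last assertion follows from \eqref{eq:u}.
\end{proof}

\subsection{Bounding the full Hessian}

On a compact K\"ahler manifold, the squared $L^2$ norms of $\nabla\nabla v$ and $dd^cv$ differ by a Ricci term. On $U$ the boundary term involves $|\nabla v|^2$, whose flux is not controlled. We get around this by viewing $\partial v$ as a section of the projective completion of $T^*U$, with a Fubini-Study metric on the fibres. The boundary term then involves only $\log|\nabla v|$. The computation is a variant of Lichnerowicz's classical comparison between the $\partial$-energy and the $\bar\partial$-energy of a map.

\begin{thm}\label{thm:hess}
Let $v$ be smooth on $U\times I$. Assume that $\nabla v$, $dd^cv$ and $\dot v$ belong to $L^2$, and that $\nabla v(\cdot,t_1)\in L^2(U)$. Then $\nabla^2v\in L^2$.
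\end{thm}

\begin{proof}
Set $Q=|\nabla v|^2$ and $f(x)=L\log(1+x/L)$. Below $f$, $f'$ and $f''$ are evaluated at $Q$. They satisfy
$$
0<f'\le1,\qquad f''<0,\qquad f'+Qf''=f'^2,\qquad f'\sqrt Q\le\sqrt L .
$$
Write $\partial Q=A+B$, where $A_k=\sum_jv_{jk}v_{\bar j}$ and $B_k=\sum_jv_jv_{k\bar j}$. Since antiholomorphic covariant derivatives commute,
$$
\dv(f'B)=f'\big(|dd^cv|^2+\langle\nabla\Delta v,\nabla v\rangle\big)+f''\,\mathrm{Re}\sum(\overline{A_k+B_k})B_k .
$$
Subtract twice this quantity from $\Delta f=f'\Delta Q+f''|A+B|^2$, and use \eqref{eq:bochner}. The third derivatives and the cross terms cancel:
$$
\Delta f-2\dv(f'B)=f'\big(|\nabla\nabla v|^2-|dd^cv|^2+\Ric(\nabla v,\nabla v)\big)+f''\big(|A|^2-|B|^2\big).
$$
As $|A|^2\le Q|\nabla\nabla v|^2$, we infer
\begin{equation}\label{eq:key}
\Delta f-2\dv(f'B)\ge f'^2|\nabla\nabla v|^2-|dd^cv|^2+f'\,\Ric(\nabla v,\nabla v).
\end{equation}

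Along the flow, \eqref{eq:bochner} expresses the last term as
$$
f'\,\Ric(\nabla v,\nabla v)=\partial_tf-2\dv(f'\dot v\,\partial v)+2\dot v\big(f'\Delta v+f''\langle\nabla Q,\nabla v\rangle\big).
$$
Now $Q|f''|\le f'$, so that $|f''\langle\nabla Q,\nabla v\rangle|\le f'(|\nabla\nabla v|+|dd^cv|)$. Inserting this in \eqref{eq:key} gives
$$
\Box f+\tfrac12f'^2|\nabla\nabla v|^2\le2\dv Z+C_n\big(\dot v^2+|dd^cv|^2\big),\qquad Z:=f'(\dot v\,\partial v-B).
$$

Multiply by $\eta_k$, integrate over $U\times I$ and use \eqref{eq:mass}. Two terms involve derivatives of $\eta_k$, and both tend to zero when $L$ is fixed:
\begin{itemize}
\item $|Z|\le\sqrt L(|\dot v|+|dd^cv|)$ belongs to $L^2$, so $\iint\eta_k\dv Z\to0$;
\item $e^{f/L}=1+Q/L$ belongs to $L^1$, so $f$ has no flux by Lemma \ref{lem:flux}(i).
\end{itemize}
Since $0\le f\le Q$ and $S\ge-n/t_1$, we are left with
$$
\frac12\iint f'^2|\nabla\nabla v|^2\le\int Q(\cdot,t_1)+C\iint\big(Q+\dot v^2+|dd^cv|^2\big),
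$$
where $C$ does not depend on $L$. We conclude by letting $L\to+\infty$, since $f'\nearrow1$.
\end{proof}

\begin{rem}
The statement fails for singularities along a divisor. For the metric $|z|^{2a}|dz|^2$ on the punctured disc, with $a>0$, the function $\mathrm{Re}\,z$ is harmonic with finite energy, but its Hessian is not square integrable. This is what \eqref{eq:codim} rules out.
\end{rem}

\section{Proof of Theorem A}

The pointwise computations below are of the type used on manifolds in \cite{Zha09,ST16}. What has to be checked each time is the absence of flux.

\subsection{Bounding $\nabla u$}

\begin{prop}\label{prop:grad}
On $U\times I$ we have $|\nabla u|+|\nabla\f|+|\nabla\dot\f|\le C$.
\end{prop}

\begin{proof}
Decreasing $t_1$ slightly, we may assume that $\nabla u(\cdot,t_1)\in L^2(U)$. Proposition \ref{prop:ric} and Theorem \ref{thm:hess} give $\nabla^2u\in L^2$. Set $Q=|\nabla u|^2$ and $q=\sqrt{1+Q}$. Then $\nabla q\in L^2$, so $q$ has no flux. By \eqref{eq:u} and \eqref{eq:bochner},
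\begin{equation}\label{eq:Q}
\Box Q\le-|\nabla^2u|^2+2|\nabla\tau|\sqrt Q,\qquad \Box q=\frac{\Box Q}{2q}+\frac{|\nabla Q|^2}{4q^3}\le|\nabla\tau| .
\end{equation}
The function $w=(t-t_1)q+\tau+u^2$ is positive and has no flux. It follows from \eqref{eq:tau} that
$$
\Box w\le q-2Q+C\le C' .
$$
Proposition \ref{prop:max}(i) bounds $w$, hence $\nabla u$, since $I$ is arbitrary.

For $0<t_0<t_1$, the family $(\om_{t_0+t})$ is a weak flow with reference form $\theta_{t_0}$. Thus $\f_t-(t-t_0)\dot\f_t$ also has bounded gradient. Taking linear combinations bounds $\nabla\f$ and $\nabla\dot\f$.
\end{proof}

\subsection{Bounding $S$ from above}

\begin{lem}\label{lem:dot}
Let $v$ be smooth and bounded on $U\times I$, with $\nabla v$ and $dd^cv$ in $L^2$. Then $\dot v$ has no flux.
\end{lem}

\begin{proof}
We have
$$
\int\dot v\,\Delta\eta_k=\frac d{dt}\int v\,\Delta\eta_k+n(n-1)\int_Uv\,dd^c\eta_k\wedge\Ric(\om_t)\wedge\om_t^{n-2}.
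$$
The integrals $\int v\,\Delta\eta_k$ tend to zero uniformly on $I$, so the first term on the right contributes nothing in the limit. By \eqref{eq:u} and Stokes' theorem, $t$ times the last integral equals
$$
-\int_Udv\wedge d^c\eta_k\wedge(\om-\om_t)\wedge\om_t^{n-2}-\int_Udu\wedge d^c\eta_k\wedge dd^cv\wedge\om_t^{n-2}.
$$
Since $\tau$ and $\nabla u$ are bounded, this is at most $C\int|\nabla\eta_k|(|\nabla v|+|dd^cv|)$ in absolute value. Its time integral tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Propositions \ref{prop:basic} and \ref{prop:schwarz}, it remains to bound $S$ from above. Lemma \ref{lem:dot} shows that $S=\dot u/t$ has no flux. The function $Q=|\nabla u|^2$ is bounded, so \eqref{eq:tau}, \eqref{eq:Q} and \eqref{eq:u} give
$$
\Box(Q+\tau)\le C-|dd^cu|^2\le C'-|\Ric|^2/C' .
$$
For $A$ large, $w=(t-t_1)S+A(Q+\tau)$ therefore satisfies
$$
\Box w\le S+(t-t_1)|\Ric|^2+AC'-A|\Ric|^2/C'\le C .
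$$
This function is bounded from below and has no flux. Proposition \ref{prop:max}(i) yields $(t-t_1)S\le C$, and $I$ is arbitrary.
\end{proof}

\section{The normalized flow on Fano varieties}

\subsection{Monotonicity of the entropy}

Let $W^{1,2}(U)$ denote the Sobolev space of $(U,\om_t)$. Lemma \ref{lem:cutoff} shows that $\mathcal C^\infty_c(U)$ is dense in it. We need a weak form of the Sobolev inequality of \cite{GPSS23}, which has a short proof.

\begin{lem}\label{lem:sob}
For fixed $t$ and $p=2n/(2n-1)$, every $w\in W^{1,2}(U)$ satisfies
$$
\Big(\int|w|^{2p}\Big)^{1/p}\le C\int\big(|\nabla w|^2+w^2\big).
$$
\end{lem}

\begin{proof}
Let $0\le\xi\in\mathcal C_c^\infty(U)$ with $\int_U\xi^2d\mu\le1$. By H\"older's inequality, $(1+\xi)\mu/\om_Y^n$ is bounded in a fixed Lebesgue space of exponent $>1$. Theorem \ref{thm:egz} provides a solution of $(\theta_t+dd^cv)^n=c_\xi(1+\xi)\mu$ with $|v|\le C$ and $c_\xi\ge C^{-1}$.

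The function $z=v-\f_t$ is uniformly bounded, and $\Delta z\ge C^{-1}\xi^{1/n}-n$. For $w\in\mathcal C_c^\infty(U)$,
$$
\int w^2e^z\Delta z=-\int e^z\big(w^2|\nabla z|^2+2w\langle\nabla w,\nabla z\rangle\big)\le\int e^z|\nabla w|^2 .
$$
Hence $\int w^2\xi^{1/n}\le C\int(|\nabla w|^2+w^2)$, and we conclude by duality.
\end{proof}

For $\sigma>0$, let $\nu(\om_t,\sigma)$ be the infimum of
$$
\mathcal W(\om_t,w,\sigma)=\int\Big(\sigma\big(4|\nabla w|^2+Sw^2\big)-w^2\log w^2\Big)-n\log\sigma
$$
over all bounded $w\in W^{1,2}(U)$ with $\int w^2=1$. It satisfies $\nu(a\om_t,a\sigma)=\nu(\om_t,\sigma)$. By Lemma \ref{lem:sob} and Jensen's inequality, $\nu(\om_t,\cdot)$ is bounded from below on compact subsets of $]0,+\infty[$.

\begin{thm}\label{thm:entropy}
If $X$ is projective, then $\nu(\om_{t_1},\sigma+t_2-t_1)\le\nu(\om_{t_2},\sigma)$.
\end{thm}

\begin{proof}
Let $D$ be an ample divisor containing the singular set, so that $\Omega=X\setminus D$ is a Stein manifold. The analytic set $D\cap U$ has locally zero $W^{1,2}$-capacity. To compute $\nu(\om_{t_2},\sigma)$, it is therefore enough to use functions $\sqrt{a+w^2}$ of unit norm, with $a>0$ and $w\in\mathcal C^\infty_c(\Omega)$. Fix such a function.

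\smallskip
\emph{Step 1: the conjugate heat equation.} Exhaust $\Omega$ by smooth strictly pseudoconvex domains $\Omega_j\Subset\Omega$ containing the support of $w$. Choose $\xi_j\in\mathcal C_c^\infty(\Omega_j,[0,1])$ equal to $1$ on $\Omega_{j-1}$. Solve, backward in time,
$$
(\partial_t+\Delta)\rho_j=\xi_jS\rho_j,\qquad \rho_j(\cdot,t_2)=a+w^2,\qquad \rho_j=a\text{ on }\partial\Omega_j .
$$
The solution is smooth on $\overline\Omega_j\times I$. By Theorem A, $C^{-1}\le\rho_j\le C$ with $C$ independent of $j$.

Write $v=\rho_j-a=m\,r$, where $r$ is a plurisubharmonic defining function of $\Omega_j$ and $m$ is smooth. By Stokes' theorem,
$$
\int_{\Omega_j}\big((\Delta v)^2-|dd^cv|^2\big)\om_t^n=n(n-1)\int_{\partial\Omega_j}m^2\,d^cr\wedge dd^cr\wedge\om_t^{n-2}\ge0 .
$$
On the other hand
$$
\frac d{dt}\int_{\Omega_j}|\nabla v|^2\om_t^n=-2\int_{\Omega_j}\dot v\,\Delta v\;\om_t^n-n(n-1)\int_{\Omega_j}dv\wedge d^cv\wedge\Ric(\om_t)\wedge\om_t^{n-2}.
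$$
In the last integral, insert \eqref{eq:u} and integrate the term $dd^cu$ by parts. There is no boundary term, because $dv$ restricts to zero on $\partial\Omega_j$. Since $\tau$ and $\nabla u$ are bounded, the resulting integrand is bounded by $C(|\nabla v|^2+|\nabla v||dd^cv|)$. As $\dot v+\Delta v$ is bounded, we obtain
$$
\frac d{dt}\int_{\Omega_j}|\nabla v|^2\om_t^n\ge\int_{\Omega_j}\big(|dd^cv|^2-C|\nabla v|^2-C\big)\om_t^n .
$$

We apply Gronwall's lemma from $t_2$ and extract a limit $\rho$ which solves $(\partial_t+\Delta)\rho=S\rho$ on $\Omega\times I$, with
$$
C^{-1}\le\rho\le C,\qquad \sup_I\int|\nabla\rho|^2\le C,\qquad dd^c\rho\in L^2 .
$$
Since $D\cap U$ has zero capacity, $\rho$ is a weak solution on $U\times I$, hence a smooth one. It has no flux, so $\int\rho=1$ at all times.

\smallskip
\emph{Step 2: integrability.} Theorem \ref{thm:hess} gives $\nabla^2\rho\in L^2$. Set $Q=|\nabla\rho|^2$. Integrating $\eta_k\beta_L(Q)\langle\nabla\rho,\nabla\rho\rangle$ by parts and letting $k\to+\infty$, we get
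$$
\iint\beta_L(Q)\,Q\le C\iint\beta_L(Q)|\nabla^2\rho|\le C\Big(\iint\beta_L(Q)\,Q\Big)^{1/2}\|\nabla^2\rho\|_{L^2}.
$$
Hence $Q\in L^2$. Also $\nabla S\in L^2$, by Proposition \ref{prop:max}(iii) applied to $e^{-S}$.

\smallskip
\emph{Step 3: the function $G=Q/\rho$ has no flux.} By \eqref{eq:bochner},
$$
|(\partial_t+\Delta)G|+\frac{|\nabla G|^2}{1+G}\le C\big(|\nabla^2\rho|^2+|\Ric|^2+|\nabla S|^2+Q^2+1\big)\in L^1 .
$$
Set $z_L=G-\beta_L(G)$. By dominated convergence, $z_L$ and $(\partial_t+\Delta)z_L$ tend to zero in $L^1$ as $L\to+\infty$. Likewise $z_L(\cdot,t)\to0$ in $L^1(U)$ for every $t$. Now
$$
\int z_L\,\Delta\eta_k=\int\eta_k(\partial_t+\Delta-S)z_L-\frac d{dt}\int\eta_kz_L .
$$
The flux integrals of $z_L$ are thus small for large $L$, uniformly in $k$. Since $\beta_L(G)$ is bounded, the claim follows.

\smallskip
\emph{Step 4: conclusion.} Set $\sigma_t=\sigma+t_2-t$ and
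$$
P=\sigma_t\,(G+S\rho-2\Delta\rho)-\rho\log\rho-n\rho\log\sigma_t .
$$
Perelman's pointwise identity \cite[Proposition 9.1]{Per02} gives $(\partial_t+\Delta-S)P\ge0$. Hence
$$
\frac d{dt}\int\eta_kP\ge-\int P\,\Delta\eta_k .
$$
By Lemma \ref{lem:dot}, $\Delta\rho=S\rho-\dot\rho$ has no flux. Thus $P$ has none. Moreover $\int\eta_k\Delta\rho\to0$ at each time, so $\int\eta_kP\to\mathcal W(\om_t,\sqrt\rho,\sigma_t)$. This quantity is therefore non-decreasing, and the theorem follows.
\end{proof}

\subsection{Perelman's estimates}

Assume now that $X$ is Fano, that $\om\in c_1(X)$ and that $\chi=-\om$. Then $T_{max}=1$. A weak solution of the normalized flow is a rescaled weak flow
$$
\tilde\om_s=\frac{\om_t}{1-t}=\om+dd^c\phi_s,\qquad t=1-e^{-s},\qquad \phi_s=\frac{\f_t}{1-t}.
$$
Proposition \ref{prop:max}(ii) is unaffected by this rescaling. In the rest of this section, all operators and integrals refer to $\tilde\om_s$, and constants are independent of $s\ge1$.

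Let $V$ be the total volume. The Ricci potential is defined by
$$
\tilde\om_s-\Ric(\tilde\om_s)=dd^ch_s,\qquad \int e^{-h_s}=V,
$$
where $h_s$ equals $\partial_s\phi_s=\dot\f_t+\phi_s$ up to a function of $s$. By Theorem A and Proposition \ref{prop:grad}, the quantities $h$, $\nabla h$ and $S$ are bounded on compact time intervals. The measure $e^{-h}\tilde\om_s^n$ is proportional to $e^{-\phi_s}\mu$. Setting $a(s)=V^{-1}\int he^{-h}\le0$, we thus have
$$
\Delta h=n-S,\qquad \partial_s\log(e^{-h}\tilde\om_s^n)=a-h,\qquad \Box h=h-a .
$$

\begin{proof}[Proof of Theorem B(i)]
We can now follow Perelman's argument, as presented in \cite{SeT08}. For $s\ge1$, Proposition \ref{prop:basic} gives $S\ge-n$. Theorem \ref{thm:entropy} gives
\begin{equation}\label{eq:ls}
\nu(\tilde\om_s,\sigma)\ge\nu\big(\om_{1/2},\,t-\tfrac12+(1-t)\sigma\big)\ge-C\qquad\text{for }0<\sigma\le1 .
\end{equation}

\emph{Step 1: non-collapsing.} Suppose that $S\le r^{-2}$ on $B(x,r)$, with $x\in U$ and $r\le1$. Let $V(r)$ be the volume of this ball. Test \eqref{eq:ls} with $\sigma=r^2$ and a multiple of $(r-d(x,\cdot))_+$. By Jensen's inequality,
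$$
\log\big(V(r)/r^{2n}\big)\ge-C-C\,V(r)/V(r/2).
$$
As long as $V(r)>3^{2n}V(r/2)$, halving $r$ decreases $V(r)/r^{2n}$. This process stops, because $x$ is a smooth point. Hence $V(r)\ge C^{-1}r^{2n}$ for the original radius.

\smallskip
\emph{Step 2: $h$ is bounded from below.} Using $\int\Delta e^{-h}=0$, we find $\mathcal W(\tilde\om_s,V^{-1/2}e^{-h/2},1)=n+a+\log V$. So $a$ is bounded, by \eqref{eq:ls}. Choose $C_1\ge-\inf a$ such that $\partial_sh=n-S+h-a\le h+C_1$.

If $h<-C_1-1$ on a non-empty open set at some time, this persists at all later times. The $e^{-h}\tilde\om_s^n$-measure of that set then grows exponentially, which is impossible. Hence $v:=h+C_1+2\ge1$. It satisfies $\Box v=v-b$, where $b=b(s)$ is bounded.

\smallskip
\emph{Step 3: $|\nabla v|^2+S\le Cv$.} For any function $N$,
$$
\Box\frac Nv=\frac{\Box N-N}v+\frac{bN}{v^2}+\frac2v\Big\langle\nabla\frac Nv,\nabla v\Big\rangle .
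$$
Set $Q=|\nabla v|^2$ and $G=Q/v$. Where $Q>0$ we have $\Box Q-Q=-|\nabla^2v|^2\le-|\nabla Q|^2/2Q$. Since $\nabla Q=v\nabla G+G\nabla v$, this gives
$$
\Box G\le\frac{bG-G^2/2}v+\frac1v\langle\nabla G,\nabla v\rangle .
$$
Proposition \ref{prop:max}(ii) yields $G\le\max\big(2\sup|b|,\ \sup_UG(\cdot,1)\big)$.

Next, $N=2Q-\Delta v$ satisfies $\Box N-N\le-|dd^cv|^2\le-(\Delta v)^2/n$. Where $N/v$ exceeds a large constant, we have $-\Delta v\ge N/2$ and $N^2/4n\ge bN/v$. At such points $\Box(N/v)\le2|\nabla v||\nabla(N/v)|$. The same maximum principle bounds $N/v$.

\smallskip
\emph{Step 4: $v$ is bounded from above.} Let $V_{i,l}$ be the volume of $\{i\le\log_2v\le l\}$. Since $U$ is connected and $\inf h\le0$, the function $v$ takes the value $2^j$ whenever $C_1+2<2^j<\sup v$. By Step 3, $\sqrt v$ is uniformly Lipschitz. Applying Step 1 to a ball of radius $C^{-1}2^{-j/2}$, we get for such $j$
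\begin{equation}\label{eq:slab}
V_{j-1,j+1}\ge C^{-1}2^{-nj}.
\end{equation}

Let $w=\zeta(\log_2v)$, where $\zeta$ is $1$-Lipschitz, equals $1$ on $[i,l]$ and vanishes outside $[i-1,l+1]$. By Step 3, both $|\nabla w|$ and $|\nabla w||\nabla v|$ are uniformly bounded. Moreover $\int Sw^2=n\int w^2+2\int w\langle\nabla w,\nabla v\rangle$. Thus \eqref{eq:ls} gives, if $V_{i,l}>0$,
$$
\log V_{i-1,l+1}\ge-C-C\,V_{i-1,l+1}/V_{i,l}.
$$
Consequently there is $\e>0$ such that $V_{i-1,l+1}\le\e$ implies $V_{i,l}\le2^{-4n}V_{i-1,l+1}$.

Fix a large integer $m_0$. The intervals $[m,3m]$, for $m=4^km_0$ and $0\le k\le V/\e$, are disjoint. One of them therefore satisfies $V_{m,3m}\le\e$, and then
$$
V_{2m-1,2m+1}\le\e\,2^{-4n(m-1)} .
$$
If $m_0$ is large enough, this contradicts \eqref{eq:slab} unless $\sup v\le2^{2m}$.

Hence $h$ is uniformly bounded, and so are $\nabla h$ and $S$, by Step 3. Step 1 now gives the volume estimate. Since the total volume is $V$, the diameter is bounded.
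\end{proof}

\subsection{Convergence}

Let $\mathcal E$ be the Monge-Amp\`ere energy and $J$ Aubin's functional, and set $\mathcal F(\phi)=\mathcal E(\phi)+\log\int_Ue^{-\phi}d\mu$. Assume that $X$ admits a K\"ahler-Einstein metric. We use the following facts:
\begin{itemize}
\item this metric is unique up to $\Aut_0(X)$ \cite{BBEGZ19};
\item there is $\delta>0$ such that $\mathcal F(\phi)\le C-\delta\inf_{g\in\Aut_0(X)}J(g^*(\om+dd^c\phi))$ for all bounded $\om$-psh functions $\phi$ \cite{Dar17};
\item for every $p$, the integral $\int_Ue^{-p\phi}d\mu$ is bounded on sets of potentials with $\sup\phi=0$ and bounded $J$ \cite{BBEGZ19}.
\end{itemize}

\begin{proof}[Proof of Theorem B(ii)]
Along the flow,
$$
\frac d{ds}\mathcal F(\phi_s)=\frac1V\int h(1-e^{-h})\ge0 .
$$
The right hand side is thus integrable on $[1,+\infty[$. Moreover, for each $s_0\ge2$ there is $g\in\Aut_0(X)$ with $J(g^*\tilde\om_{s_0})\le C$.

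For $|s-s_0|\le1$, write $g^*\tilde\om_s=\om+dd^c\phi'_s$ with $\sup\phi'_{s_0}=0$ and $\partial_s\phi_s'=h_s\circ g$. Then
$$
(\om+dd^c\phi_s')^n=Ve^{h_s\circ g}\,\frac{e^{-\phi_s'}\mu}{\int_Ue^{-\phi_s'}d\mu}.
$$
Since $h$ is bounded, the third fact and Theorem \ref{thm:egz} bound $\phi'_{s_0}$, hence $\phi_s'$. The bound on $\tau$ in Proposition \ref{prop:schwarz} depends only on bounds for the potential and its time derivative. It gives $g^*\tilde\om_s\ge C^{-1}\om$ for $|s-s_0|\le1/2$.

These metrics are therefore uniformly equivalent to $\om$ on each compact subset of $U$. By the interior estimates of \cite{ShW12}, all their derivatives are locally bounded. Any limit flow, as $s_0\to+\infty$, has bounded potentials and satisfies $h(1-e^{-h})=0$. It is thus a constant K\"ahler-Einstein flow. The result follows from uniqueness up to $\Aut_0(X)$.
\end{proof}

\section{K\"ahler-Einstein spaces}\label{sec:rcd}

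In this last section $X$ is again an arbitrary log terminal compact K\"ahler space. We take $\chi=-\lambda\om$ and consider $\om_{KE}=\om+dd^c\f$, where $\f$ is bounded, smooth on $U$, and $\om_{KE}^n=e^{-\lambda\f}\mu$. Then $(1-\lambda t)\om_{KE}$ is a weak flow, with potential
$$
(1-\lambda t)\f+n\int_0^t\log(1-\lambda s)\,ds .
$$
Lemmas \ref{lem:cutoff} and \ref{lem:sob} therefore hold for $\om_{KE}$, and Theorem \ref{thm:hess} applies to functions independent of time. All norms now refer to $\om_{KE}$.

\begin{prop}\label{prop:eigen}
If $v\in W^{1,2}(U)$ and $\Delta v=-\kappa v$ for a constant $\kappa$, then $\nabla v$ is bounded.
\end{prop}

\begin{proof}
We first show that $dd^cv\in L^2(U)$. Let $M$ be a regularized maximum, with $M(x,y)=\max(x,y)$ when $|x-y|\ge1$. The form
$$
\om_\e=\om+dd^cM\big((1-\e)\f+\e\psi,\ \e\psi/2-\sup|\f|-2\big)
$$
is K\"ahler on $U$. Near the exceptional divisor it equals $(1-\e/2)\om+\e\om_Y/2$, so it extends to a K\"ahler form on $Y$. It converges to $\om_{KE}$ in $\mathcal C^\infty_{loc}(U)$ as $\e\to0$.

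Given $\xi\in\mathcal C_c^\infty(U)$, solve $w_\e-\Delta_{\om_\e}w_\e=\xi$ on $Y$. Integration by parts on this compact K\"ahler manifold gives
$$
\int_Y\big(w_\e^2+2|\nabla w_\e|_{\om_\e}^2+|dd^cw_\e|_{\om_\e}^2\big)\om_\e^n=\int_Y\xi^2\om_\e^n .
$$
A limit $w\in W^{1,2}(U)$ solves $w-\Delta w=\xi$. Such a solution is unique, because $\mathcal C_c^\infty(U)$ is dense in $W^{1,2}(U)$. Hence $\|dd^c(1-\Delta)^{-1}\xi\|_{L^2(U)}\le\|\xi\|_{L^2(U)}$. By density this holds for all $\xi\in L^2(U)$, and in particular for $\xi=(1+\kappa)v$.

Theorem \ref{thm:hess} now gives $\nabla^2v\in L^2(U)$, so $q=\sqrt{1+|\nabla v|^2}$ belongs to $W^{1,2}(U)$. By \eqref{eq:bochner}, $\Delta q\ge-Cq$ on $U$. By density, this inequality can be tested against every non-negative element of $W^{1,2}(U)$. Moser's iteration, based on Lemma \ref{lem:sob}, shows that $q$ is bounded.
\end{proof}

We conclude as in \cite{Sze24}, by means of the following criterion of Honda.

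\begin{thm}[\cite{Hon18}]\label{thm:honda}
Let $(Z,d,\mathfrak m)$ be a compact metric measure space. Assume that an open set $U$ of full measure is locally isometric to a Riemannian $N$-manifold with volume measure $\mathfrak m$ and $\Ric\ge\lambda$. Assume also that:
\begin{itemize}
\item[(a)] there are $\eta_k\in\mathcal C_c^\infty(U,[0,1])$, eventually equal to $1$ on each compact subset of $U$, with $\sup_k\int|\Delta\eta_k|\,d\mathfrak m<+\infty$;
\item[(b)] Sobolev functions with gradient bounded by $1$ have $1$-Lipschitz representatives;
\item[(c)] the inclusion $W^{1,2}\subset L^2$ is compact;
\item[(d)] the eigenfunctions of the Laplacian are Lipschitz.
\end{itemize}
Then $(Z,d,\mathfrak m)$ is an $\mathrm{RCD}(\lambda,N)$ space.
\end{thm}

\begin{proof}[Proof of Theorem C]
Let $Z$ be the completion of $U$, and let $V(r)=\vol B(x,r)$ for $x\in U$ and $r\le1$. Applying Lemma \ref{lem:sob} to $(r-d(x,\cdot))_+$ gives $r^2V(r/2)^{1/p}\le CV(r)$. Iterating, we get $V(r)\ge C^{-1}r^{4n}$. As the total volume is finite, $Z$ is compact.

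Condition (a) is Lemma \ref{lem:cutoff}. Condition (b) holds because $d$ is the length distance of $U$. Condition (c) follows from Lemma \ref{lem:sob} and Rellich's theorem on compact subsets of $U$. Condition (d) is Proposition \ref{prop:eigen}. Thus $Z$ is an $\mathrm{RCD}(\lambda,2n)$ space.

Finally, the Bishop-Gromov inequality gives $\mathfrak m(B(z,r))\ge C^{-1}r^{2n}$ for all $z\in Z$ and $r\le1$. Hence $\mathcal H^{2n}\le C\mathfrak m$, and $Z\setminus U$ is $\mathcal H^{2n}$-negligible. It follows that $\mathfrak m=\mathcal H^{2n}$, so $Z$ is non-collapsed.
\end{proof}

\end{document}
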